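# The speed of equidistribution of Fekete points: an Erdős–Turán theorem in several complex variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a weighted compact subset of $\mathbb C^n$, or of a polarized projective manifold, whose extremal function is Hölder continuous. We prove that interpolation nodes of degree $k$ with Lebesgue constant $\Lambda$ approximate the equilibrium measure, on smooth test functions, with error $O(\log(k\Lambda)/k)$. This bound is sharp. For Fekete points we obtain the error $O(\log k/k)$ and Wasserstein distance $O(\sqrt{\log k/k})$. For real sets the Wasserstein distance and the discrepancy are $O(\log^2k/k)$. All these powers of $k$ are optimal. The same estimates hold for Bergman measures and $\beta$-ensembles. As an application we prove, for continuous positive densities, the pointwise asymptotics of Christoffel functions on real domains conjectured by Bloom and Levenberg.

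## 1. Introduction

### 1.1. Setting

Let $X$ be a connected projective manifold of dimension $n$. Let $L$ be an ample line bundle with a smooth metric $h_0$ of curvature $\omega>0$. Put
$$dd^c=\tfrac i\pi\partial\bar\partial,\qquad \mathsf V=\int_X\omega^n,\qquad dV=\omega^n/\mathsf V,\qquad \mathrm{MA}(u)=(\omega+dd^cu)^n/\mathsf V .$$
The space $H_k=H^0(X,L^k)$ has dimension $N_k=\mathsf Vk^n/n!+O(k^{n-1})$. For $s\in H_k$ and a function $\Phi$, write $|s|$ for the pointwise $h_0^k$-norm and $|s|_\Phi=|s|e^{-\Phi}$.

Let $K\subset X$ be compact and $Q:K\to\mathbb R$ continuous. The extremal function is
$$\varphi=\sup\{u:\ u\text{ is }\omega\text{-psh and }u\le Q\text{ on }K\}.$$
Our only standing hypothesis is:

**(H)** $\varphi$ is finite and Hölder continuous, with some exponent $\alpha\in(0,1]$.

The equilibrium measure $\mu_{\rm eq}=\mathrm{MA}(\varphi)$ is a probability measure on $K$. The definition of $\varphi$ gives
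$$\varphi\le Q\ \text{ on }K,\qquad \sup_X|s|_{k\varphi}=\sup_K|s|_{kQ}\quad(s\in H_k).\tag{1.1}$$

The classical case of $K\subset\mathbb C^n$ with a weight $w=e^{-U}$ corresponds to $X=\mathbb P^n$, $L=\mathcal O(1)$ and $Q=U-\frac12\log(1+|z|^2)$. Then $H_k$ is the space of polynomials of degree at most $k$, and $\varphi=V_{K,U}-\frac12\log(1+|z|^2)$, where $V_{K,U}$ is the weighted Green function. Here (H) holds as soon as $V_{K,U}$ is $\alpha$-Hölder near $K$. Indeed, if $u$ is a competitor for $\varphi$ and $g$ is a unitary map near the identity, then $u\circ g-C\|g-1\|^\alpha$ is also a competitor.

Hypothesis (H) is known for Hölder weights on $X$, on domains with $C^2$ boundary [DMN], on smooth generic real submanifolds [Vu], and on uniformly polynomially cuspidal sets [PP, AN]. The last class contains the closures of all bounded Lipschitz domains in $\mathbb R^n$ or $\mathbb C^n$.

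For a set $F=\{x_1,\dots,x_{N_k}\}\subset K$, let $\mu_F$ be its uniform probability measure. Its *Lebesgue constant* $\Lambda(F)$ is the least $\Lambda$ such that
$$\sup_K|s|_{kQ}\le\Lambda\max_F|s|_{kQ}\qquad(s\in H_k).$$
It is a *Fekete set* if it maximizes the weighted Vandermonde determinant $|\det(e_i(x_j))|\prod_je^{-kQ(x_j)}$, where $(e_i)$ is a basis of $H_k$. By Cramer's rule, Fekete sets have $\Lambda(F)\le N_k$. Finally, put
$$\operatorname{dist}_\gamma(\mu,\mu')=\sup\Big\{\Big|\int g\,d(\mu-\mu')\Big|:\ \|g\|_{C^\gamma(X)}\le1\Big\}.$$
The distance $\operatorname{dist}_1$ is equivalent to the Wasserstein distance.

### 1.2. Previous results

Bloom and Levenberg [BL] found the leading asymptotics of weighted Vandermonde determinants and of their integrals. They asked whether Fekete measures converge to $\mu_{\rm eq}$, whether Bergman measures do, and whether the latter converge pointwise on real domains. Berman, Boucksom and Witt Nyström [BB, BBW] answered the first two questions.

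In one variable, precise rates go back to Erdős and Turán [ET], Blatt [Bl] and Totik [To1]. These results use the polynomial whose zeros are the nodes. Beyond the planar case, the best rates I know for Fekete sets are the following.

* Lev and Ortega-Cerdà [LO] proved $\operatorname{dist}_1\asymp k^{-1/2}$ when $K=X$ and the metric is smooth and positively curved.
* Dinh, Ma and Nguyên [DMN] proved $\operatorname{dist}_\gamma=O(k^{-\gamma/36+\varepsilon})$, $0<\gamma\le2$, for $C^2$ domains in $\mathbb C^n$. Their method gives smaller exponents for the sets treated in [Vu, AN]. Dinh and Nguyên [DN] extended it to $\beta$-ensembles.
* Wu [Wu] proved $\operatorname{dist}_2=O(\sqrt{\log k/k})$ for Hölder weights on $C^2$ domains in Riemann surfaces.

The pointwise conjecture is known in one variable [To2], and for model domains such as the ball and simplex by work of Bos, Xu and Kroó–Lubinsky (see [BL, KL]). Huang [Hu] recently proved it, together with bulk universality, for centrally symmetric convex bodies. The conjecture was raised again in [BO].

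### 1.3. New results

For $0<\eta\le1$ define
$$R_t(\eta)=\begin{cases}\eta^t,&0<t<1,\\ \eta\log(e/\eta),&t=1,\\ \eta,&t>1,\end{cases}$$
and put $R_t(\eta)=1$ for $\eta>1$. Each $R_t$ is nondecreasing and concave.

Call $K$ *real* if there is an embedding $X\subset\mathbb P^d$, with $\mathcal O(1)|_X=L^a$ for some $a\ge1$, under which $K\subset\mathbb R^d$. Compact subsets of $\mathbb R^n$ and of the sphere $S^n$ are examples.

**Theorem A.** *Assume (H). Let $k\ge2$, let $F\subset K$ have $N_k\ge1$ points and finite Lebesgue constant, and put*
$$\eta=\frac{\log(k\Lambda(F))}{k}.$$
*The following hold with constants independent of $k$ and $F$.*

1. *For every $\gamma>0$, $\ \operatorname{dist}_\gamma(\mu_F,\mu_{\rm eq})\le C_\gamma R_{\gamma/2}(\eta)$.*
2. *If $K$ is real, then $\operatorname{dist}_\gamma(\mu_F,\mu_{\rm eq})\le C_\gamma R_{\gamma}(\eta)$.*
3. *If $K$ is real, then for every real polynomial $P$ on $\mathbb R^d$ of degree at most $m_0$,*
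$$|\mu_F(P\ge0)-\mu_{\rm eq}(P\ge0)|\le C_{m_0}R_1(\eta).$$

Part 3 bounds the discrepancy over all balls, half-spaces or spherical caps. For Fekete sets the theorem gives the following.

| Quantity | Upper bound | Lower bound in examples |
|---|---|---|
| $\operatorname{dist}_\gamma$, $\gamma>2$ | $\log k/k$ | $1/k$ |
| $\operatorname{dist}_2$ | $\log^2k/k$ | $1/k$ |
| $\operatorname{dist}_\gamma$, $\gamma<2$ | $(\log k/k)^{\gamma/2}$ | $k^{-\gamma/2}$ |
| $\operatorname{dist}_1$ and discrepancy, $K$ real | $\log^2k/k$ | $1/k$ |

Now let $\nu$ be a probability measure on $K$ and let $\beta>0$. Suppose that
$$\sup_K|s|_{kQ}\le A_k\Big(\int|s|_{kQ}^\beta\,d\nu\Big)^{1/\beta}\qquad(s\in H_k).\tag{1.2}$$
The Bernstein–Markov property means that one can take $\log A_k=o(k)$. One can take $A_k\le k^C$ if $Q$ is Hölder and $\nu(B(x,r))\ge cr^\tau$ for $x\in K$ and $r<1$ (see §7).

The *$\beta$-ensemble* is the random configuration whose density with respect to $\nu^{\otimes N_k}$ is proportional to the $\beta$-th power of the weighted Vandermonde determinant. The *Bergman function* is $B_k=\sum_i|s_i|^2_{kQ}$, where $(s_i)$ is an orthonormal basis of $H_k$ in $L^2(e^{-2kQ}\nu)$.

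**Theorem B.** *Assume (H) and (1.2). For every $t>0$, with probability at least $1-e^{-\beta t}$, the $\beta$-ensemble satisfies the conclusions of Theorem A with $\eta=(\log(kA_k)+t)/k$. If $\beta=2$, the Bergman measure $N_k^{-1}B_k\nu$ satisfies them, in place of $\mu_F$, with $\eta=\log(kA_k)/k$.*

In the classical case, let $W_k$ be the maximal weighted Vandermonde determinant in the monomial basis. Let $Z_k$ be the integral of the squared weighted determinant against $\nu^{\otimes N_k}$. Put $l_k=\frac n{n+1}kN_k$, and let $\delta^w(K)=\lim W_k^{1/l_k}$ be the weighted transfinite diameter. The next result gives the error term in the limit theorems of [BL].

**Theorem C.** *Assume (H), and (1.2) with $\beta=2$. Then*
$$\frac{\log W_k}{l_k}=\log\delta^w(K)+O\Big(\frac{\log k}k\Big),\qquad \frac{\log Z_k}{2l_k}=\log\delta^w(K)+O\Big(\frac{\log(kA_k)}k\Big).$$

Our last theorem proves the pointwise conjecture of [BL, §4] for continuous positive densities, with no convexity or symmetry assumption.

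**Theorem D.** *Let $K\subset\mathbb R^n$ be compact with $\alpha$-Hölder Green function, for instance the closure of a bounded Lipschitz domain, and let $w\equiv1$. Let $\nu$ be a Bernstein–Markov probability measure on $K$. Suppose that $d\nu=f\,dx$ on an open subset $\Omega$ of $\mathbb R^n$ contained in $K$, with $f$ continuous and positive. Then $\mu_{\rm eq}$ has a continuous density $c$ on $\Omega$, and*
$$N_k^{-1}B_k(x)f(x)\longrightarrow c(x)\quad\text{locally uniformly in }\Omega.$$
*If moreover $f$ is $\alpha$-Hölder and $A_k\le k^C$, then $c$ is locally $\alpha$-Hölder, and the error is locally $O\big((\log^2k/k)^{\alpha/(n+\alpha)}\big)$.*

### 1.4. Sharpness

*Dependence on $\Lambda$.* Let $K$ be the unit ball of $\mathbb C^n$. Let $F$ be a Fekete set multiplied by $e^{-\lambda/k}$, where $\log k\le\lambda\le k$. Then $\Lambda(F)\le e^\lambda N_k$, so $\eta\le C\lambda/k$. On the other hand,
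$$\int|z|^2d(\mu_{\rm eq}-\mu_F)\ge1-e^{-2\lambda/k}\ge c\eta .$$
Thus Theorem A is sharp up to a constant for smooth test functions, logarithm included.

*Fekete sets.* The Fekete points of $[-1,1]$ are the zeros of $(1-x^2)P_k'(x)$, where $P_k$ is the Legendre polynomial. Its two leading coefficients give $\int x^2d(\mu_F-\mu_{\rm eq})=1/(4k-2)$. Products of these sets are Fekete sets for $[-1,1]^n\subset(\mathbb P^1)^n$ [BTW], and a fraction $1/(k+1)$ of their points lies in the hyperplane $x_1=1$. So in every dimension the rate $1/k$ cannot be improved, for smooth test functions or for the discrepancy.

*Rough test functions.* Suppose $\mu_{\rm eq}$ dominates a multiple of volume on an $s$-dimensional cube. Divide the cube into at least $2N_k$ cubes of side $\asymp N_k^{-1/s}$, and place a bump on each one whose interior misses $F$. This gives $\operatorname{dist}_\gamma\ge cN_k^{-\gamma/s}$ for any $N_k$ points. The cases $s=2n$ (take $K=X$, $Q=0$) and $s=n$ (take a real ball) give $k^{-\gamma/2}$ and $k^{-\gamma}$.

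*Theorem C.* For the unit torus with Haar measure, $\delta^w=1$ and $W_k^2\ge Z_k=N_k!$. So the order $\log k/k$ is attained.

I do not claim that the logarithms are necessary for exact Fekete sets. In the smooth positive case, [LO] has no logarithm for $\gamma\le1$.

### 1.5. The idea

The variational method recovers $\mu_F$ by differentiating the logarithm of the maximal Vandermonde determinant with respect to the weight. If a convex function is known up to an error $\varepsilon$, its derivative at a point is in general known only up to $\sqrt\varepsilon$. Its *average* derivative over a unit interval, however, is known up to $O(\varepsilon)$.

The new step is an approximate linear relation between $F$ and $n+1$ Fekete sets of higher degree, for auxiliary weights that we may choose freely (Proposition 4.3). It comes from a Koszul complex. Averaging over the auxiliary weights leaves $F$ fixed and turns every other term into an average derivative. No square root is lost.

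## 2. Estimates with polynomial loss

Let $M\ge2$ be a parameter. Constants $C$ may depend on the fixed geometric data and on constants in the hypotheses of the statement at hand. They never depend on $M$ or on the degrees. We write $A\preceq B$ for $A\le M^CB$.

A *weight of degree $p$* is a continuous function $\Phi$ on $X$ with $p\omega+dd^c\Phi\ge0$. It is *tame* if
$$p\preceq1\qquad\text{and}\qquad|\Phi(x)-\Phi(y)|\preceq\operatorname{dist}(x,y)^\alpha.$$
Put $\|s\|_\Phi^2=\int|s|_\Phi^2\,dV$. Let $B_\Phi=\sum|s_i|_\Phi^2$, where $(s_i)$ is a basis of $H_p$ orthonormal for this norm.

A set $F\subset X$ of $N_p$ points is *good for $\Phi$* if $\sup_X|s|_\Phi\preceq\max_F|s|_\Phi$ for all $s\in H_p$. Fekete sets on $X$ for a tame weight are good.

We use the Hörmander–Demailly theorem [De] in the following form. Suppose that $p\omega+dd^c\Phi+\operatorname{Ric}\omega\ge\omega$, with $\Phi$ possibly singular. Then every $\bar\partial$-closed $L^p$-valued $(0,q)$-form $f$ with $q\ge1$ and $\|f\|_\Phi<\infty$ equals $\bar\partial u$ for some $u$ with $\|u\|_\Phi\le C\|f\|_\Phi$.

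**Lemma 2.1.** *There is $p_0=p_0(X,L,h_0)$ such that every tame weight $\Phi$ of degree $p$ has these properties.*

* (a) $\sup\Phi-\inf\Phi\le Cp\log M$.
* (b) $\sup_X(|s|_\Phi+|\nabla s|_\Phi)\preceq\|s\|_\Phi$ *for $s\in H_p$, where $\nabla$ is the Chern connection of $h_0^p$.*
* (c) *If $p\ge p_0$, every $\bar\partial$-closed square-integrable $L^p$-valued $(0,q)$-form $f$, $q\ge1$, equals $\bar\partial u$ with $\|u\|_\Phi\preceq\|f\|_\Phi$.*
* (d) *If $p\ge p_0$, there is $s=(s_0,\dots,s_n)\in H_p^{n+1}$ with $1\preceq|s|_\Phi\preceq1$ on $X$.*

*Proof.* Normalize $\sup\Phi=0$. Choose $r=M^{-C}$ so that on each ball of radius $r$ the function $\Phi$ varies by at most $1$, and $L^p$ has a holomorphic frame $e$ with $C^{-1}\le|e|_\Phi\le C$ and $|\nabla e|_\Phi\le Cp$. A constant multiple of the $p$-th power of a fixed local frame of $L$ will do.

(a) The uniform Skoda estimate [GZ] gives $\int e^{-c\Phi/p}dV\le C$ for a fixed $c>0$. Restrict the integral to the ball of radius $r$ about a minimum point of $\Phi$.

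(b) Apply the mean value inequality and Cauchy's estimate to $s/e$ on these balls.

(c) Take $p_0$ with $p_0\omega+\operatorname{Ric}\omega\ge\omega$, and put $\Phi'=(1-p_0/p)\Phi$. Then $p\omega+dd^c\Phi'\ge p_0\omega$, and $|\Phi-\Phi'|\le C\log M$ by (a). Apply the Hörmander–Demailly theorem with $\Phi'$.

(d) We first show that $1\preceq B_\Phi(x)$ for every $x$. Choose $g_x\le0$ equal to $n\log|z|$ in a coordinate ball of fixed size centered at $x$, bounded outside it, and with $dd^cg_x\ge-C\omega$, all uniformly in $x$. Enlarge $p_0$ to absorb this constant.

Let $\chi$ be a cutoff supported in $B(x,r)$, equal to $1$ on $B(x,r/2)$, with $|d\chi|\le C/r$. Solve $\bar\partial u=\bar\partial(\chi e)$ with the weight $\Phi'+g_x$. Then $\|u\|_\Phi\preceq1$, and $u(x)=0$ because $|z|^{-2n}$ is not integrable. The section $\chi e-u$ shows that $1\preceq B_\Phi(x)$.

Now take independent standard complex Gaussian sections $s_0,\dots,s_n$ in $(H_p,\|\cdot\|_\Phi)$. With probability at least $1/2$ we have $\|s\|_\Phi^2\le2(n+1)N_p$. In that case $|s|_\Phi+|\nabla s|_\Phi\preceq1$ by (b). The lower bound on $B_\Phi$ gives
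$$\mathbb P(|s(x)|_\Phi\le\varepsilon)\preceq\varepsilon^{2n+2}\qquad(x\in X).$$
Take a $\delta$-net of $X$ with $O(\delta^{-2n})$ points, where $\delta<r$, and put $\varepsilon=\delta^{(2n+1)/(2n+2)}$. The probability that $|s|_\Phi\le\varepsilon$ at some point of the net is $\preceq\delta$. If $\delta$ is a large negative power of $M$, some $s$ therefore satisfies the upper bounds and has $|s|_\Phi>\varepsilon$ on the net. The gradient bound then gives $|s|_\Phi\ge c\varepsilon-M^C\delta\ge c\varepsilon/2$ on all of $X$. ∎

## 3. Vandermonde determinants and energy

For bounded $\omega$-psh $u$, the Monge–Ampère energy is
$$E(u)=\frac1{(n+1)\mathsf V}\sum_{i=0}^n\int_Xu\,(\omega+dd^cu)^i\wedge\omega^{n-i}.$$
A path $u_t$ is a *subgeodesic* if $(x,\tau)\mapsto u_{\operatorname{Re}\tau}(x)$ is $\omega$-psh. We use the following standard facts [BBGZ, Be2, GZ].

* $E$ is nondecreasing, $E(u+c)=E(u)+c$, and $E(u)\le\int u\,dV$.
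* Along affine segments and along smooth paths, $\frac d{dt}E(u_t)=\int\dot u_t\,\mathrm{MA}(u_t)$.
* $E$ is convex along subgeodesics.
* Every bounded $\omega$-psh $u$ is joined to $0$ by a subgeodesic $(u_t)_{0\le t\le1}$, the weak geodesic, with $|u_t-u_{t'}|\le\|u\|_\infty|t-t'|$ and $E(u_t)=tE(u)$.

Let $(e_i)$ be a basis of $H_p$ orthonormal for $\|\cdot\|_0$, and put
$$\mathcal D_p(\Phi)=\max_{X^{N_p}}\Big(\log|\det(e_i(x_j))|-\sum_j\Phi(x_j)\Big).$$

**Proposition 3.1.** *After enlarging $p_0$, every tame weight $\Phi$ of degree $p\ge p_0$ satisfies*
$$\big|\mathcal D_p(\Phi)+pN_pE(\Phi/p)\big|\le Cp^n\log M.$$

This is a quantitative form of the main theorem of [BB]. For Riemann surfaces see [Wu]. The two convexity arguments below come from Donaldson [Do] and Berndtsson [Be1], as used in [BBGZ]. Related quantitative energy comparisons appear in [ME].

*Proof.* The left side is unchanged when a constant is added to $\Phi$, so assume $\sup\Phi=0$. Put $N=N_p$ and $u=\Phi/p$. By Lemma 2.1(a), $\|u\|_\infty\le C\log M$.

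Let $G(\Phi)$ be the Gram matrix of $(e_i)$ for $\|\cdot\|_\Phi$, and put $\mathcal L(\Phi)=-\frac12\log\det G(\Phi)$. The squared weighted determinant has integral $N!\det G(\Phi)$ against $dV^{\otimes N}$. Applying Lemma 2.1(b) in each of the $N$ variables gives $|\mathcal D_p(\Phi)+\mathcal L(\Phi)|\le CN\log M$. It remains to prove
$$|\mathcal L(\Phi)-pNE(u)|\le CN\log M.$$
We use the Tian–Catlin–Zelditch theorem [Ze]: for the zero weight, $B_0=\sum|e_i|^2$ satisfies $B_0/N=1+O(1/p)$ in $C^2(X)$.

*Upper bound.* Choose $(e_i)$ orthogonal for $\|\cdot\|_\Phi$ as well, with $\|e_i\|_\Phi=e^{-\lambda_i}$. Then $\mathcal L(\Phi)=\sum\lambda_i$ and $|\lambda_i|\le Cp\log M$. The path
$$\psi_t=\frac1{2p}\log\Big(\frac1N\sum_ie^{2t\lambda_i}|e_i|^2\Big)$$
is a smooth subgeodesic, and $\psi_0=O(p^{-2})$ in $C^2$. By convexity,
$$E(\psi_1)\ge E(\psi_0)+\frac1p\sum_i\lambda_i\int\frac{|e_i|^2}{B_0}\,\mathrm{MA}(\psi_0)\ge\frac{\mathcal L(\Phi)}{pN}-\frac{C\log M}p .$$
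By Lemma 2.1(b),
$$\psi_1=u+\tfrac1{2p}\log(B_\Phi/N)\le u+C\log M/p .$$
Monotonicity of $E$ gives $\mathcal L(\Phi)\le pNE(u)+CN\log M$.

*Lower bound.* Let $u_t$ be the weak geodesic from $0$ to $u$, and put $f(t)=\mathcal L((p-p_0)u_t)$. Regard $H_p$ as the space of holomorphic $n$-forms with values in $L^p\otimes K_X^{-1}$. The corresponding metric on this bundle has curvature
$$(p-p_0)(\omega+dd^c_{x,\tau}u_{\operatorname{Re}\tau})+p_0\omega+\operatorname{Ric}\omega\ \ge\ \omega.$$
Berndtsson's theorem [Be1] says that, for a semipositive family of metrics, minus the logarithm of the Gram determinant is subharmonic in $\tau$. Hence $f$ is convex. (The bounded case follows from the smooth one by decreasing regularization [BK]. The spare $\omega$ and a small multiple of $|\tau|^2$ absorb the loss of positivity.)

We have $f(0)=0$. For fixed $p$ and $t\to0$, expansion of the determinant gives
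$$f(t)=(p-p_0)\int u_tB_0\,dV+O(t^2).$$
Moreover,
$$\int u_tB_0\,dV\ge N\int u_t\,dV-\frac{CNt\|u\|_\infty}p\ge tN\Big(E(u)-\frac{C\|u\|_\infty}p\Big).$$
Therefore $f(1)\ge f'(0+)\ge pNE(u)-CN\log M$. Finally, $|\mathcal L(\Phi)-f(1)|\le p_0N\|u\|_\infty\le CN\log M$. ∎

## 4. A cancellation between interpolation sets

The first lemma says that an automorphism which commutes with an exact complex up to small rank has a small alternating log-determinant. The bound does not involve the dimensions of the spaces.

**Lemma 4.1.** *Let $0\to\mathcal C^0\xrightarrow{D_0}\cdots\xrightarrow{D_n}\mathcal C^{n+1}\to0$ be an exact sequence of finite-dimensional Hilbert spaces, and let $T_j$ be an automorphism of $\mathcal C^j$. Suppose that all nonzero singular values of the $D_j$ and $T_j$ lie in $[\Gamma^{-1},\Gamma]$, and that*
$$\operatorname{rank}(T_{j+1}D_j-D_jT_j)\le r\qquad(0\le j\le n).$$
*Then*
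$$\Big|\sum_j(-1)^j\log|\det T_j|\Big|\le6(n+1)\,r\log\Gamma.$$

*Proof.* Put $D_j'=T_{j+1}D_jT_j^{-1}$. Write $J(A)$ for the sum of the logarithms of the nonzero singular values of a map $A$.

Let $Y_j=\ker D_j=\operatorname{im}D_{j-1}$, with $Y_0=0$ and $Y_{n+1}=\mathcal C^{n+1}$. Let $a_j$ and $b_j$ be the values of $J$ on the isomorphisms $Y_j\to T_jY_j$ and $\mathcal C^j/Y_j\to\mathcal C^j/T_jY_j$ induced by $T_j$. Multiplicativity of determinants gives
$$\log|\det T_j|=a_j+b_j,\qquad J(D_j')-J(D_j)=a_{j+1}-b_j.$$
Since $a_0=b_{n+1}=0$, it follows that
$$\sum_j(-1)^j\log|\det T_j|=\sum_j(-1)^j\big(J(D_j)-J(D_j')\big).$$

The maps $D_j$ and $D_j'$ have the same rank, and their nonzero singular values lie in $[\Gamma^{-3},\Gamma^3]$. Their difference has rank at most $r$. By Weyl's inequality, the $(i+r)$-th largest singular value of either map is at most the $i$-th of the other. Pairing the singular values in this way leaves at most $r$ unpaired on each side. Hence $|J(D_j)-J(D_j')|\le6r\log\Gamma$. ∎

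Let $\Phi$ and $\Theta$ be tame weights of degrees $k,p\ge p_0$. By Lemma 2.1(d), choose $s\in H_p^{n+1}$ with $1\preceq|s|_\Theta\preceq1$. Consider the Koszul complex
$$\mathcal C^j=\textstyle\bigwedge^j\mathbb C^{n+1}\otimes H_{k+jp},\qquad Df=s\wedge f\qquad(0\le j\le n+1),$$
with the norms $\|\cdot\|_{\Phi+j\Theta}$.

**Lemma 4.2.** *This complex is exact and $\|D\|\preceq1$. Every $f\in\ker D$ equals $Dg$ for some $g$ with $\|g\|\preceq\|f\|$.*

*Proof.* We follow Hörmander's division argument [Hö]. The bound on $D$ is clear.

Let $\mathcal A^{j,q}$ be the space of square-integrable $(0,q)$-forms with values in $\bigwedge^j\mathbb C^{n+1}\otimes L^{k+jp}$, with weight $\Phi+j\Theta$. Put $\mathcal A^{-1,q}=0$. The operator $D$ acts on the coefficients and commutes with $\bar\partial$. Let $\iota$ be contraction with the smooth vector given in a local frame by $(\bar s_i/\sum_l s_l\bar s_l)_i$. Then $D\iota+\iota D=1$. By Lemma 2.1(b), the weighted pointwise norms of $\iota$ and $\bar\partial\iota$ are $\preceq1$.

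We prove the following by induction on $j$, for all $q\ge0$: if $f\in\mathcal A^{j,q}$ and $Df=\bar\partial f=0$, then $f=Dg$ with $\bar\partial g=0$ and $\|g\|\preceq\|f\|$.

For $j=0$ we have $f=\iota Df=0$. For $j\ge1$, put
$$g_0=\iota f,\qquad f_1=\bar\partial g_0=(\bar\partial\iota)\wedge f\in\mathcal A^{j-1,q+1}.$$
Then $Dg_0=f$ and $Df_1=\bar\partial f_1=0$. By induction, $f_1=Dg_1$ for some $\bar\partial$-closed $g_1\in\mathcal A^{j-2,q+1}$. Solve $\bar\partial u=g_1$ by Lemma 2.1(c), taking $u=0$ if $j=1$. Then $g=g_0-Du$ is $\bar\partial$-closed and satisfies $Dg=f$. Each step loses at most a fixed power of $M$. The case $q=0$ is the lemma. ∎

An *algebraic weight of degree $m$* is a function $\frac12\log\sum_i|\sigma_i|^2$, where the finitely many sections $\sigma_i\in H_m$ have no common zero.

**Proposition 4.3.** *Let $\Phi,\Theta$ be tame weights of degrees $k,p$, with $p_0\le k\le p\le2k$. For $0\le j\le n+1$, let $F_j$ be good for $\Phi+j\Theta$. Let $v=\Psi_1-\Psi_0$ be a difference of two algebraic weights of degree $m$, where $1\le m\le k$, and suppose that $\|v\|_\infty\le C\log M$. Then*
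$$\Big|\sum_{j=0}^{n+1}(-1)^j\binom{n+1}j\sum_{x\in F_j}v(x)\Big|\le Cmk^{n-1}\log M.$$

*Proof.* Evaluation on $F_j$ identifies $H_{k+jp}$ with $\bigoplus_{x\in F_j}L_x^{k+jp}$. Give $\mathcal C^j$ the norm $\big(\sum_{x\in F_j}|f(x)|^2_{\Phi+j\Theta}\big)^{1/2}$. By goodness and Lemma 2.1(b), this changes the previous norm by a factor between $M^{-C}$ and $M^C$. By Lemma 4.2, the nonzero singular values of $D$ in the new norms lie in $[M^{-C},M^C]$.

Take $\sigma,\sigma'\in H_m$ with no zeros on $\bigcup F_j$. Let $T_j$ be the operator on $\mathcal C^j$ that multiplies the value at each $x\in F_j$ by $\sigma'(x)/\sigma(x)$. It is diagonal, and
$$\log|\det T_j|=\binom{n+1}j\sum_{x\in F_j}\log\Big|\frac{\sigma'(x)}{\sigma(x)}\Big|.$$

Suppose that $f=\sigma g$ with $g\in\bigwedge^j\mathbb C^{n+1}\otimes H_{k+jp-m}$. Uniqueness of interpolation gives $T_jf=\sigma'g$, and similarly $T_{j+1}(\sigma\,s\wedge g)=\sigma'\,s\wedge g$. Thus $DT_jf=T_{j+1}Df$. Such $f$ form a subspace of codimension
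$$\binom{n+1}j\big(N_{k+jp}-N_{k+jp-m}\big)\le Cmk^{n-1}.$$
Lemma 4.1 now gives
$$\Big|\sum_j(-1)^j\binom{n+1}j\sum_{F_j}\log\Big|\frac{\sigma'}\sigma\Big|\Big|\le Cmk^{n-1}\Big(\log M+\max_{\bigcup F_j}\Big|\log\Big|\frac{\sigma'}\sigma\Big|\Big|\Big).\tag{4.1}$$

Let $\sigma$ and $\sigma'$ be standard complex Gaussian combinations of the sections defining $\Psi_0$ and $\Psi_1$, respectively. For each $x$,
$$\log|\sigma'(x)/\sigma(x)|=v(x)+\log|\xi'_x|-\log|\xi_x|,$$
where $\xi_x$ and $\xi_x'$ are standard complex Gaussian variables. The expectation of this expression is $v(x)$. By Jensen's inequality,
$$\mathbb E\max_{x\in\bigcup F_j}\big|\log|\xi_x|\big|\le\log\sum_{x\in\bigcup F_j}\mathbb E\big(|\xi_x|+|\xi_x|^{-1}\big)\le C\log M,$$
and the same holds for $\xi'$. Take expectations in (4.1). ∎

## 5. The basic estimate

Fix $F$ as in Theorem A, and write
$$S(g)=\int g\,d(\mu_F-\mu_{\rm eq}).$$

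**Theorem 5.1.** *Let $M\ge k\Lambda(F)$. Let $v=\Psi_1-\Psi_0$ be a difference of two tame algebraic weights of degree $m\ge1$, with $\|v\|_\infty\le C\log M$. Then*
$$|S(v)|\le C\,\frac{m\log M}k.$$

*Proof.* If $m>k$ or $k<p_0$, use $|S(v)|\le2\|v\|_\infty$. Otherwise put $l=\lceil k/m\rceil$ and $p=lm$, so that $k\le p\le2k$. For $0\le t\le1$ and $0\le j\le n+1$ define
$$\Theta_t=l\big((1-t)\Psi_0+t\Psi_1\big),\qquad \Phi_{j,t}=k\varphi+j\Theta_t,\qquad k_j=k+jp.$$
The weights $\Theta_t$ and $\Phi_{j,t}$ have degrees $p$ and $k_j$, and they are tame uniformly in $t$.

Put $F_{0,t}=F$, which is good for $k\varphi$ by (1.1). For $j\ge1$, let $F_{j,t}$ be a configuration attaining $\mathcal D_{k_j}(\Phi_{j,t})$. Define
$$b_j(t)=N_{k_j}\int v\,\mathrm{MA}(\Phi_{j,t}/k_j),\qquad r_j(t)=\sum_{x\in F_{j,t}}v(x)-b_j(t).$$
Then $r_0(t)=N_kS(v)$ for all $t$.

The asymptotics of $N_{k_j}$ give
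$$b_j(t)=\frac1{n!}\int v\,\Big(k(\omega+dd^c\varphi)+j(p\omega+dd^c\Theta_t)\Big)^n+O(k^{n-1}\log M).$$
The main term is a polynomial in $j$ of degree at most $n$, so its $(n+1)$-st finite difference vanishes. Together with Proposition 4.3, this gives, for every $t$,
$$\Big|N_kS(v)+\sum_{j=1}^{n+1}(-1)^j\binom{n+1}jr_j(t)\Big|\le Cmk^{n-1}\log M.\tag{5.1}$$

Let $j\ge1$. The function $t\mapsto\mathcal D_{k_j}(\Phi_{j,t})$ is a maximum of affine functions with bounded slopes, so it is Lipschitz. Wherever it is differentiable, its derivative is the slope $-jl\sum_{F_{j,t}}v$ of any maximizer. Hence, for almost every $t$,
$$\frac d{dt}\Big[\mathcal D_{k_j}(\Phi_{j,t})+k_jN_{k_j}E(\Phi_{j,t}/k_j)\Big]=-jl\,r_j(t).$$
By Proposition 3.1, the bracket is $O(k^n\log M)$ at $t=0$ and at $t=1$. Therefore
$$\Big|\int_0^1r_j(t)\,dt\Big|\le\frac{Ck^n\log M}l\le Cmk^{n-1}\log M.$$
Integrating (5.1) over $t$ gives $N_k|S(v)|\le Cmk^{n-1}\log M$. ∎

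## 6. Proof of Theorem A

We may assume that $\eta<1$ and $\alpha\le1/2$. Take $M=k\Lambda(F)$ unless stated otherwise.

Fix an embedding $X\subset\mathbb P^d$ with $\mathcal O(1)|_X=L^a$, using the given one if $K$ is real. A smooth change of $h_0$ can be absorbed into $Q$, so we may assume that $h_0^a$ is the Fubini–Study metric. Then $0$ is an algebraic weight of degree $am$ for every $m\ge1$.

### 6.1. Polynomial test functions

Represent points of $\mathbb P^d$ by unit vectors $Z\in\mathbb C^{d+1}$. Let $\Pi_l$ be the space of real functions on $\mathbb P^d$ that are given on the unit sphere by polynomials in $Z,\bar Z$ of degree at most $l$.

**Lemma 6.1.** *For $l\ge1$ and $g\in\Pi_l$, we have $|S(g)|\le C\eta\,l^2\|g\|_\infty$.*

*Proof. Step 1.* For a Hermitian operator $A$ on $(\mathbb C^{d+1})^{\otimes m}$, put $g_A(Z)=\langle AZ^{\otimes m},Z^{\otimes m}\rangle$. Define
$$b=\sup\{|S(g_A)|/m:\ m\ge1,\ \|A\|\le1\}\le2.$$
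We claim that $b\le C\eta$.

Let $\|A\|\le1$. The components of $(1+A/4)^{1/2}Z^{\otimes m}$ define the algebraic weight $\frac12\log(1+g_A/4)$, of degree $am$. This weight is bounded by $1$ and has Lipschitz constant $O(m)$. Hence
$$|S(\log(1+g_A/4))|\le Cm\eta,$$
by Theorem 5.1 if $m\le k$, and trivially if $m>k$. Expand the logarithm and use $g_A^j=g_{A^{\otimes j}}$. This gives
$$\frac b4\le C\eta+\sum_{j\ge2}\frac{4^{-j}}j\,jb=C\eta+\frac b{12},$$
which proves the claim.

*Step 2.* Let $dW$ be the invariant probability measure on $\mathbb P^d$, and put $c_m=\binom{m+d}d$. The Berezin transform is
$$\mathcal B_mh(Z)=c_m\int|\langle Z,W\rangle|^{2m}h(W)\,dW.$$
It equals $g_A$ for $A=c_m\int h(W)\,W^{\otimes m}(W^{\otimes m})^*\,dW$. For $h=1$ this operator is the projection onto the symmetric tensors. Hence $\|A\|\le\|h\|_\infty$ for real $h$, and Step 1 gives
$$|S(\mathcal B_mh)|\le C\eta m\|h\|_\infty.\tag{6.1}$$

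The operator $\mathcal B_m$ commutes with the unitary group, whose representation on $L^2(\mathbb P^d)$ is multiplicity free. It therefore preserves $\Pi_l$.

Write $W=Z\cos\theta+Z'\sin\theta$ up to phase, with $Z'\perp Z$ a unit vector and $0\le\theta\le\pi/2$. The probability measure $c_m\cos^{2m}\theta\,dW$ is invariant under $Z'\mapsto-Z'$. Under this measure, the mean of $\sin^2\theta$ is $1-c_m/c_{m+1}=d/(m+d+1)$.

For $h\in\Pi_l$, the function $\theta\mapsto h(Z\cos\theta+Z'\sin\theta)$ is a trigonometric polynomial of degree at most $l$. By Bernstein's inequality, its second derivative is bounded by $l^2\|h\|_\infty$. In Taylor's formula the linear term cancels by symmetry, so
$$\|\mathcal B_mh-h\|_\infty\le Cl^2m^{-1}\|h\|_\infty.$$
For $m=\lceil2Cl^2\rceil$, the operator $\mathcal B_m$ is thus invertible on $\Pi_l$, with inverse of norm at most $2$. Apply (6.1) to $h=\mathcal B_m^{-1}g$. ∎

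**Lemma 6.2.** *Suppose that $K$ is real, and fix a closed cube $I\subset\mathbb R^d$ containing $K$. For every real polynomial $P$ of degree at most $m$, where $m\ge1$, we have $|S(P)|\le C\eta m\|P\|_I$.*

*Proof.* We may assume that $\|P\|_I=1$ and $p_0\le m\le k$. The Green function $V_I$ is the maximum of the Green functions of the sides of $I$, so it is $\frac12$-Hölder. By §1.1, the function $\psi=V_I-\frac12\log(1+|z|^2)$ is $\frac12$-Hölder on $\mathbb P^d$. Thus $m\psi|_X$ is a tame weight of degree $am$. By Lemma 2.1(d) and scaling, there is a tuple $s$ of sections with $1\preceq|s|_{m\psi}\le M^{-1}$.

Fix $\theta\in\mathbb R$. Let $\sigma_0,\sigma_1\in H_{am}$ correspond to the polynomials $1$ and $1+\frac12e^{i\theta}P$. The Bernstein–Walsh inequality gives $|\sigma_i|_{m\psi}\le3/2$ on $X$. Put
$$\Psi_i=\tfrac12\log(|\sigma_i|^2+|s|^2).$$
These algebraic weights satisfy $|\Psi_i-m\psi|\le C\log M$. They are tame, because Lemma 2.1(b) gives $|d\Psi_i|\le C(|\nabla\sigma_i|+|\nabla s|)/|s|\preceq1$.

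Since $V_I=0$ on $K$, we have
$$\Psi_1-\Psi_0=\log\big|1+\tfrac12e^{i\theta}P\big|+O(M^{-2})\qquad\text{on }K.$$
Theorem 5.1 gives $|S(\log|1+\frac12e^{i\theta}P|)|\le C\eta m$, uniformly in $\theta$. The lemma follows from the identity
$$P=\frac2\pi\int_0^{2\pi}\log\big|1+\tfrac12e^{i\theta}P\big|\cos\theta\,d\theta\qquad\text{on }I.\qquad∎$$

### 6.2. Parts 1 and 2

Let $\|g\|_{C^\gamma(X)}\le1$. Extend $g$ to $\mathbb P^d$ with bounded $C^\gamma$ norm.

For part 1, lift $g$ to a neighborhood of the unit sphere of $\mathbb C^{d+1}$ and multiply by a cutoff. Apply Jackson's theorem on a cube containing the sphere, and average over $Z\mapsto e^{i\theta}Z$. This gives $g_l\in\Pi_l$ with $\|g-g_l\|_\infty\le Cl^{-\gamma}$. For part 2, Jackson's theorem on $I$ gives real polynomials $g_l$ of degree at most $l$ with $\|g-g_l\|_I\le Cl^{-\gamma}$.

Put $\kappa=2$ in the first case and $\kappa=1$ in the second. Apply Lemma 6.1 or Lemma 6.2 to $g_1$ and to the differences $g_{2^i}-g_{2^{i-1}}$. For every $J\ge0$ we obtain
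$$|S(g)|\le C\eta\sum_{i=0}^J2^{i(\kappa-\gamma)}+C2^{-J\gamma}.$$
Choosing $2^{J\kappa}\asymp1/\eta$ gives $|S(g)|\le CR_{\gamma/\kappa}(\eta)$.

### 6.3. Part 3

Here constants may depend on $m_0\ge1$. We may assume that the section $\sigma_P\in H_{am_0}$ defined by $P$ is nonzero, and we normalize $\sup_X|\sigma_P|=1$. After subtracting a real polynomial that vanishes on $X$, we may assume that the coefficients of $P$ are bounded by $C$, because the spaces involved are finite-dimensional.

Dinh, Nguyên and Sibony [DNS] proved that Monge–Ampère measures of Hölder potentials are moderate. That is, $\int e^{-cu}d\mu_{\rm eq}\le C$ for all $\omega$-psh $u$ with $\sup u=0$. Taking $u=(am_0)^{-1}\log|\sigma_P|$, we find $c_0\in(0,1]$ such that
$$\mu_{\rm eq}(|P|\le\delta)\le C\delta^{c_0}\qquad(\delta>0).\tag{6.2}$$

Put $\varepsilon=\frac12\eta^{2/c_0}$, so that $1/\varepsilon\le k^C$. For $t\in\mathbb R$, consider the algebraic weight
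$$\Psi_t=\frac12\log\Big(\frac{|P-t|^2+\varepsilon^2}{(1+|z|^2)^{m_0}}+\varepsilon^4\Big).$$
Its Lipschitz constant is at most $C(1+|t|)\varepsilon^{-2}$, and its supremum norm is at most $C\log((2+|t|)/\varepsilon)$. Theorem 5.1 with $M=k\Lambda(F)(2+|t|)$ gives $|S(\Psi_t)|\le C\eta\log(2+|t|)$.

On $K$ we have
$$\tfrac12\log\big((P-t)^2+\varepsilon^2\big)=\Psi_t+\tfrac{m_0}2\log(1+|x|^2)+O(\varepsilon^2).$$
Using part 1 for the smooth term, we get
$$\big|S\big(\log((P-t)^2+\varepsilon^2)\big)\big|\le C\eta\log(2+|t|).\tag{6.3}$$

Let $\rho(t)=\frac1\pi\big(\frac t{t^2+\varepsilon^2}-\frac t{t^2+1}\big)$. Then $\int|\rho(t)|\log(2+|t|)\,dt\le C\log(1/\varepsilon)$, and
$$\frac12\int\log\big((y-t)^2+\varepsilon^2\big)\rho(t)\,dt=\arctan\frac y{1+\varepsilon}-\arctan\frac y{2\varepsilon}.\tag{6.4}$$
Indeed, both sides vanish at $y=0$, and both derivatives have Fourier transform $\pi(e^{-(1+\varepsilon)|\xi|}-e^{-2\varepsilon|\xi|})$.

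Put $\chi(y)=\frac12+\frac1\pi\arctan\frac{y+\sqrt\varepsilon}{2\varepsilon}$. Use (6.4) with $y=P+\sqrt\varepsilon$. Estimate the integral by (6.3) and the first arctangent by part 1. This gives $|S(\chi(P))|\le C\eta\log(1/\varepsilon)$. Moreover,
$$\mathbf 1_{y\ge0}\le\chi(y)+\sqrt\varepsilon\le\mathbf 1_{y\ge-2\sqrt\varepsilon}+2\sqrt\varepsilon.$$
With (6.2), we obtain
$$\mu_F(P\ge0)\le\mu_{\rm eq}(P>0)+C\eta\log(1/\varepsilon)+C\varepsilon^{c_0/2}\le\mu_{\rm eq}(P>0)+CR_1(\eta).$$
The same bound for $-P$, together with $\mu_{\rm eq}(P=0)=0$, gives the opposite inequality. This proves Theorem A. ∎

## 7. Proofs of Theorems B and C

We first justify the claim made after (1.2). Suppose that $|s|_{kQ}$ attains its maximum on $K$, equal to $1$, at $x$. By (1.1) and Lemma 2.1(b), $|\nabla s|\le k^Ce^{k\varphi}$ on $X$. If $Q$ is Hölder, it follows that $|s|_{kQ}\ge1/2$ on $K\cap B(x,k^{-C'})$. The lower bound on the mass of balls then gives $A_k\le k^C$.

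**Proof of Theorem B.** Put $N=N_k$. For a configuration $F=(x_1,\dots,x_N)$ with nonzero determinant, let $\ell_i$ be the Lagrange sections, normalized by $|\ell_i(x_j)|_{kQ}=\delta_{ij}$. Then $|\ell_i(y)|_{kQ}$ is the weighted determinant with $x_i$ replaced by $y$, divided by the original one. The $\beta$-th power of this denominator cancels against the density of the ensemble. Fubini's theorem therefore gives
$$\mathbb E\int|\ell_i|_{kQ}^\beta\,d\nu\le1.$$
(This device is used for planar Coulomb gases in [Am].)

Since $\Lambda(F)\le N\max_i\sup_K|\ell_i|_{kQ}$, inequality (1.2) yields
$$\mathbb E\,\Lambda(F)^\beta\le N^{\beta+1}A_k^\beta.$$
By Markov's inequality, $\Lambda(F)\le N^{1+1/\beta}A_ke^t$ with probability at least $1-e^{-\beta t}$. Theorem A gives the first assertion.

For $\beta=2$, expanding the determinant in an orthonormal basis gives $\mathbb E\mu_F=N^{-1}B_k\nu$, as in [BL, §4]. Jensen's inequality gives $\mathbb E\log\Lambda(F)\le C\log(kA_k)$. Take expectations in Theorem A and use the concavity of $R_t$. ∎

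**Proof of Theorem C.** Apply (1.1) in each variable. This gives $\log W_k=\mathcal D_k(k\varphi)+c_k$, where $c_k$ comes from the change of basis and does not depend on $K$ or $w$.

The unweighted unit torus $T$ satisfies (H); let $\varphi_T$ be its extremal function. Its maximal determinant satisfies $\sqrt{N_k!}\le W_k(T)\le N_k!$. Apply Proposition 3.1 with $M=k$ to both $K$ and $T$, and subtract:
$$\log W_k=kN_k\big(E(\varphi_T)-E(\varphi)\big)+O(k^n\log k).$$
Dividing by $l_k$ gives the first formula. Applying (1.2) in each variable gives $Z_k\le W_k^2\le A_k^{2N_k}Z_k$, and the second formula follows. ∎

## 8. Proof of Theorem D

We compare $B_k$ at nearby points by translating an extremal polynomial and damping it away from the point. Such damping is standard for Christoffel functions [To2, KL]. Theorem B then controls the averages over small balls.

Fix a compact set $J\subset\Omega$. Choose $\rho>0$ so that the closed $2\rho$-neighborhood of $J$ lies in $\Omega$. Let $\theta(r)$ be $r^\alpha$ plus the modulus of continuity of $\log f$ on that neighborhood. Put
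$$\eta_k=\max_{k/2\le p\le2k}\frac{\log(pA_p)}p,\qquad l=\lceil C_0k(r^\alpha+\eta_k)\rceil,$$
where $C_0$ is a large constant. By hypothesis $\eta_k\to0$. We take $r\le\rho$ small and $k$ large, so that $2l\le k/2$.

Let $x,x'$ lie within distance $\rho$ of $J$, with $|x-x'|\le r$, and let $p\le k$. Choose a polynomial $P$ of degree at most $p$ with $\|P\|_{L^2(\nu)}=1$ and $|P(x)|^2=B_p(x)$. With $\Delta=\operatorname{diam}K$, put
$$\widetilde P(y)=P(y+x-x')\Big(1-\frac{|y-x'|^2}{\Delta^2}\Big)^l.$$
A change of variables shows that the integral of $|\widetilde P|^2\,d\nu$ over $B(x',\rho)$ is at most $e^{\theta(r)}$. On the rest of $K$, the Bernstein–Walsh inequality and the Hölder continuity of $V_K$ give
$$|\widetilde P|\le A_k\exp\big(Ckr^\alpha-l\rho^2/\Delta^2\big)\le1/k,$$
provided $C_0$ is large enough. Since $\widetilde P(x')=P(x)$, we conclude that
$$B_p(x)\le(e^{\theta(r)}+k^{-2})\,B_{p+2l}(x').$$

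Put $b_p=fB_p/N_p$ and $\delta=\theta(r)+\eta_k$. Use the last inequality with $p=k$, and then with $p=k-2l$ and the two points exchanged. Since $N_{k\pm2l}/N_k=1+O(\delta)$, this gives
$$(1-C\delta)\,b_{k-2l}(x')\le b_k(x)\le(1+C\delta)\,b_{k+2l}(x').\tag{8.1}$$

For $x\in J$, put $c_r(x)=\mu_{\rm eq}(B(x,r))/\operatorname{vol}B(x,r)$. Average (8.1) over $x'\in B(x,r)$, and apply the discrepancy estimate of Theorem B to this ball. We obtain
$$|b_k(x)-c_r(x)|\le C\delta\,c_r(x)+Cr^{-n}R_1(\eta_k).$$
Fixing one small $r$ shows that the $b_k$ are uniformly bounded on $J$. Letting $k\to\infty$ then shows that the $c_r$ are bounded on $J$, uniformly for small $r$. Hence
$$\sup_J|b_k-c_r|\le C\theta(r)+Cr^{-n}R_1(\eta_k).\tag{8.2}$$

By (8.2), the sequence $(b_k)$ is uniformly Cauchy on $J$. So it converges locally uniformly in $\Omega$ to a continuous function $c$. By Theorem B the Bergman measures converge weakly to $\mu_{\rm eq}$, so $c$ is the density of $\mu_{\rm eq}$ on $\Omega$.

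Letting $k\to\infty$ in (8.2) gives $\sup_J|c-c_r|\le C\theta(r)$. Therefore
$$\sup_J|b_k-c|\le C\theta(r)+Cr^{-n}R_1(\eta_k).$$
Under the additional hypotheses, $\theta(r)\le Cr^\alpha$ and $R_1(\eta_k)\le C\log^2k/k$. Choosing $r^{n+\alpha}=\log^2k/k$ gives the stated rate. Finally, letting $k\to\infty$ in (8.1) gives $|c(x)-c(x')|\le C|x-x'|^\alpha$ for nearby points. ∎
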